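\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\m}{\mathbf m}
\newcommand{\Na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\dd}{\delta}
\newcommand{\ee}{\epsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\av}[1]{\langle #1\rangle}

\title{A Harnack inequality for the separation of singular mean curvature flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we prove a Harnack inequality for the distance between two weak mean curvature flows of hypersurfaces. It holds in every dimension, with no hypothesis on regularity, mean curvature, area or topology. If two disjoint flows come within distance $\dd$ at one point, then at every larger scale they lie within distance $\Lambda\dd$ on a set of definite area. Hence two sheets can touch in a limit only by creating multiplicity at least two on a set of definite size. We also obtain two strong maximum principles for arbitrary integral Brakke flows, one for small contact sets and one at the boundary of a level set flow.
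\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Multiplicity and the separation of sheets}

Ilmanen's multiplicity-one conjecture \cite{Il95} predicts that distinct sheets of an embedded mean curvature flow cannot merge in a blow-up limit. For closed surfaces in $\RR^3$, Li-Wang \cite{LW} proved it when the mean curvature is of type-$I$, and Bamler-Kleiner \cite{BK} proved it in general. Another proof at the first singular time is given in \cite{Alt}. For hypersurfaces of dimension $n\geq 3$, Han-Wang \cite{HanW} obtained it under a bound for $\int|A|^n$.

The arguments of \cite{LW} and \cite{BK} rest on the distance between neighboring sheets. This is a positive solution of an almost linear parabolic equation, so it cannot be much smaller at one point than it was, on average, at earlier times. To write that equation one needs the sheets to be smooth graphs outside a small set. In $\RR^3$ this comes from the Gauss-Bonnet theorem. In higher dimensions there is no substitute, and two separate difficulties appear:
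\begin{itemize}
\item Each sheet may be singular, may have higher multiplicity, and may be far from flat at every scale. Then there is no linear equation and no Harnack inequality.
\item Different sheets of one flow may be joined by a large set of necks.
\end{itemize}
This paper removes the first difficulty. It does not remove the second, and so it does not prove the conjecture for $n\geq3$.

\subsection{The main theorems}

For an integral Brakke flow $\{\mu_t\}$ of dimension $n$ in $\RR^{n+1}$, let $\m=\mu_t\,dt$ be its space-time measure and let $\cM$ be the support of $\m$. We compare it with a weak set flow $\cC$ (Definition \ref{def:weak}). For instance, $\cC$ may be a level set flow or the support of a second Brakke flow. For $Y=(y,s)$ we write $d(Y)=\dist(y,\cC_s)$. The remaining notations are listed in Section \ref{sec:not}.

\begin{theo}\label{theo:main}
For each $n\geq 1$ there are constants $a,\ee\in(0,1)$ and $\Lambda>1$ with the following property. Let $\{\mu_t\}$ be an integral Brakke flow and $\cC$ a weak set flow in $P_{4R}(X)$, and assume that
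\begin{equation}\label{eq:small}
\cH_P^{n+a}(\cM\cap\cC)=0.
\end{equation}
Then:
\begin{enumerate}
\item[(1).] (Strong maximum principle) $\cM\cap\cC=\emptyset$.
\item[(2).] (Harnack inequality) If $X\in\cM$ and $d(X)\leq\ee R$, then
\begin{equation}\label{eq:harnack}
\m\big(\{Y\in P_R^-(X)\;|\;d(Y)\leq\Lambda\, d(X)\}\big)\geq\ee R^{n+2}.
\end{equation}
\end{enumerate}
\end{theo}

The constants do not depend on the ratio $R/d(X)$, nor on any bound for the area ratios. Nothing is assumed about the singular sets, about the flows near the boundary of the cylinder, or about one flow lying on one side of the other. Two crossing static hyperplanes meet in a set of parabolic dimension $n+1$, so $a$ cannot exceed $1$. Our value of $a$ is small, and we do not know whether $a=1$ is allowed.

The first consequence says that a single point of contact in a limit forces multiplicity.

\begin{cor}\label{cor:limit}
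Let $\{\mu^j_t\}$ and $\{\nu^j_t\}$ be integral Brakke flows in an open set $W$, with disjoint supports for each $j$. Suppose that they converge to integral Brakke flows $\{\mu_t\}$ and $\{\nu_t\}$, whose supports meet at $X$. Then for every $P_{4R}(X)\subset\subset W$, the flow $\{\mu_t+\nu_t\}$ has multiplicity at least two on a subset of $\overline{P^-_R(X)}$ of $\m$-measure at least $\ee R^{n+2}$.
\end{cor}

The second says that a flow cannot touch itself across a set of parabolic codimension two and measure zero.

\begin{cor}\label{cor:self}
Let $\{\mu_t\}$ be an integral Brakke flow in an open set $W$, and let $Z\subset W$ be relatively closed with $\cH^n_P(Z)=0$. If $\cM\setminus Z$ is the disjoint union of two relatively open sets, then the closures of these sets in $W$ are disjoint.
\end{cor}

At the boundary of a level set flow we need no condition on the contact set.

\begin{theo}\label{theo:level}
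Let $K\subset\RR^{n+1}\times[0,\infty)$ be the level set flow of a closed set, and let $\{\mu_t\}_{t>0}$ be an integral Brakke flow with $\cM\subset K$. Then the restrictions $\mu_t\llcorner\p K_t$ agree for almost every $t$ with an integral Brakke flow, and the support of this flow is exactly $\cM\cap\p K$.
\end{theo}

Thus the part of a Brakke flow which lies on $\p K$ feels no force from the part in the interior. Moreover, a flow which is almost everywhere in the interior of $K$ never touches $\p K$.

Let $\Omega$ be a bounded smooth domain, and let $K^+$ and $K^-$ be the level set flows of $\overline\Omega$ and $\RR^{n+1}\setminus\Omega$. Their boundaries $\cM^+$ and $\cM^-$ in $\{t>0\}$ are the outer and inner flows of $\p\Omega$. By \cite[Appendix B]{HW1}, $\cM^+$ is the support of an integral Brakke flow. Since $\cM^+\subset K^-$, Theorem \ref{theo:level} gives the following.

\begin{cor}\label{cor:io}
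The set $\cM^+\cap\cM^-$ is the support of an integral Brakke flow.
\end{cor}

So if the inner and outer flows touch at one point, then they share a nonzero Brakke flow at all earlier positive times.

\subsection{Outline of the proof}

\emph{Step 1. The logarithm of the distance.} For every hyperplane $T$, the function $\log d$ is a supersolution of $\p_t-\Delta_T$. This inequality is sharp. Equality is approached near the axis of a shrinking cylinder $S^1\times\RR^{n-1}$, when $T$ contains the axis, although the gradient of $\log d$ along $T$ is large there. The logarithm is unbounded below, so it cannot separate the points where $d$ is small from the points where $d$ is extremely small. For that we need a positive power of $d$, and no positive power is a supersolution.

\emph{Step 2. A regularized distance.} We replace $\log d$ by its average over a ball whose radius is a small multiple of $d$. The nearly sharp case of Step 1 requires $d$ to be very concave in the direction normal to $T$. Semiconcavity limits how much of a ball can be of this kind. So the average gains a strict inequality, and the gain is larger than the error caused by the varying radius. This produces a function $\rho$ comparable to $d$ such that $\rho^a$ is a supersolution for all $T$ at once (Proposition \ref{prop:rho}). This is the main new point.

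\emph{Step 3. The mean value inequality.} The function $(1-(\rho/\dd)^a)^3_+$ is now a bounded subsolution on every Brakke flow. Huisken's monotonicity formula gives (\ref{eq:harnack}), and the H\"older exponent $a$ makes contact sets satisfying (\ref{eq:small}) removable.

\subsection{Relation with earlier work}

For minimal hypersurfaces, the strong maximum principle is due to Solomon-White \cite{SW} when one surface is smooth. Simon \cite{Si} proved it when both are area minimizing, by means of the Harnack inequality of Bombieri-Giusti \cite{BG}. For stationary varifolds, Ilmanen \cite{Il96} proved it when the contact set has $\cH^{n-2}$ measure zero, and Wickramasekera \cite{Wi} reached the sharp exponent $n-1$. Part (1) of Theorem \ref{theo:main} extends Ilmanen's theorem to flows, but it is weaker than \cite{Wi} in the static case.

For flows, the avoidance principle \cite{Il94,HW2} bounds the distance from below by its earlier \emph{minimum}. Choi-Haslhofer-Hershkovits-White \cite{CHHW} proved a strong maximum principle when one of the two flows is smooth. We are not aware of an earlier estimate of the form (\ref{eq:harnack}) for two singular flows.

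Several ingredients are borrowed. The inequality for the distance function in Lemma \ref{lem:dini} is of the kind studied by Ambrosio-Soner \cite{AS}. The static form of Step 1 is an analogue of Oka's lemma, see Harvey-Lawson \cite{HL}. Passing from $\log d$ to a power of $d$ is modelled on the theorem of Diederich-Forn\ae ss \cite{DF}, although here the boundary has no regularity. The implicit definition of $\rho$ follows Lieberman \cite{Li}. Step 3 is De Giorgi's truncation combined with the local monotonicity formula (cf. \cite{Ec}).

\subsection{List of notations}\label{sec:not}

\begin{itemize}
\item $P_r(X)=B_r(x)\times(t-r^2,t+r^2)$ and $P_r^-(X)=B_r(x)\times(t-r^2,t)$ for $X=(x,t)$. We omit $X$ when it is the origin.
\item $\cH^k_P$: the Hausdorff measure of the parabolic metric. Space-time has dimension $n+3$.
\item $A_t$: the time slice of a space-time set $A$.
\item For a hyperplane $T$ with orthogonal projection $\Pi$, we set $\Na^Tf=\Pi\Na f$, $\Na^\perp f=\Na f-\Na^Tf$, $\tr_TB=\tr(\Pi B)$, $\Delta_Tf=\tr_T\Na^2f$ and $L_T=\p_t-\Delta_T$. In an integral over a Brakke flow, $T$ is the tangent plane.
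\item $H$: the mean curvature vector.
\item $C$: a constant depending only on $n$, unless stated otherwise.
\end{itemize}

\subsection{The organization}

Section 2 contains the facts on weak flows that we use, and a weighted form of Brakke's inequality. In Section 3 we construct the regularized distance. Theorem \ref{theo:main} is proved in Section 4, and the other results in Section 5.

\section{Brakke flows and weak set flows}

\subsection{Definitions}

An \emph{integral Brakke flow} is a family of Radon measures $\mu_t$ with locally bounded mass, such that for almost every $t$ the measure $\mu_t$ is an integral $n$-varifold with mean curvature $H\in L^2_{loc}$, and
\begin{equation}\label{eq:brakke}
\int\psi\,d\mu_t\Big|_{t_1}^{t_2}\leq\int_{t_1}^{t_2}\!\!\int\big(\p_t\psi+\Na\psi\cdot H-\psi|H|^2\big)\,d\m
\end{equation}
for all $t_1<t_2$ and all $\psi\in C^1_c$ with $\psi\geq0$.

\begin{defi}\label{def:weak}
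A relatively closed subset $\cC$ of an open set of space-time is a \emph{weak set flow} if the following holds. Let $Y=(y,s)\in\cC$, and let $\psi$ be a smooth function with $\psi\geq\psi(Y)$ on $\cC\cap\{t\leq s\}$ near $Y$. Then $L_T\psi(Y)\leq0$ for some hyperplane $T$ with $\Na^T\psi(Y)=0$.
\end{defi}

This is the barrier form of the usual definition, see \cite{AS,HW2}. We use the following standard facts about an integral Brakke flow \cite{Br,Il94,Ec,HW2}.
\begin{enumerate}
\item[(F1)] $H\in L^2_{loc}(\m)$, and $H\perp T$ almost everywhere.
\item[(F2)] The Gaussian density is at least $1$ at every point of $\cM$.
\item[(F3)] On each compact subset of the domain, $\m(P_r(X))\leq Ar^{n+2}$ for small $r$, where $A$ depends on the flow and the subset.
\item[(F4)] $\cM$ is a weak set flow.
\end{enumerate}
If $K_0$ is closed and $u$ is the viscosity solution of the level set equation with initial value $\dist(\cdot,K_0)$, then the level set flow of $K_0$ is $K=\{u\leq0\}$. Each superlevel set $\{u\geq\sigma\}$ is a weak set flow in $\{t>0\}$ \cite{ES,AS}.

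\begin{lem}\label{lem:ball}
Let $\cC$ be a weak set flow in $B_4\times I$, and set
\begin{equation}\label{eq:d}
d(x,t)=\min\{1,\dist(x,\cC_t)\},\qquad x\in B_3.
\end{equation}
Then $d$ is lower semicontinuous and $1$-Lipschitz in $x$, and $d^2+2nt$ is nondecreasing in $t$. There is a countable set of times outside which $d$ is continuous at every point.
\end{lem}

\begin{proof}
The first two properties are clear. Let $r<d(x,t_1)$ and $\sigma>0$. The function $\psi(y,t)=|y-x|^2+(2n+\sigma)(t-t_1)-r^2$ satisfies $L_T\psi=\sigma$ for all $T$. By Definition \ref{def:weak}, there is no first time after $t_1$ at which $\cC$ meets $\{\psi\leq0\}$. This gives the monotonicity. For rational $x$, the function $d(x,\cdot)$ therefore has only countably many discontinuities, and the Lipschitz bound gives the last claim.
\end{proof}

\subsection{The weighted Brakke inequality}

\begin{defi}\label{def:adm}
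Let $v\geq0$ be a locally bounded function on an open set $O$ of space-time, and let $g(x,t,T)$ be a locally bounded function. The pair $(v,g)$ is \emph{admissible} if $L_Tv\leq g(\cdot,\cdot,T)$ in the sense of distributions for each fixed $T$, and if, outside a countable set of exceptional times, $v$ is continuous and $g$ is upper semicontinuous at every point.
\end{defi}

\begin{lem}\label{lem:weight}
Let $\zeta\geq0$ be smooth with compact support, and let $(v,g)$ be admissible near $\cM\cap\operatorname{supp}\zeta\cap\{t_1\leq t\leq t_2\}$. If $t_1,t_2$ are not exceptional, then
\begin{equation}\label{eq:weight}
\int v\zeta\,d\mu_t\Big|_{t_1}^{t_2}\leq\int_{t_1}^{t_2}\!\!\int\Big(\zeta g+v\big(\p_t\zeta+\Delta_T\zeta+2\Na\zeta\cdot H-\zeta|H|^2\big)\Big)\,d\m.
\end{equation}
\end{lem}

\begin{proof}
Suppose first that $v$ is smooth. The first variation formula for the vector field $\zeta\Na v-v\Na\zeta$ reads
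\[
\int\zeta\Na v\cdot H\,d\mu_t=\int\big(v\Na\zeta\cdot H-\zeta\Delta_Tv+v\Delta_T\zeta\big)\,d\mu_t.
\]
Inserting this into (\ref{eq:brakke}) with $\psi=v\zeta$, we get (\ref{eq:weight}) with $L_Tv$ in place of $g$. In general, we mollify $v$ in space-time. Since $L_T$ has constant coefficients, $L_T$ of the mollified $v$ is at most the mollified $g$, pointwise and for every $T$. Dominated convergence and Fatou's lemma finish the proof.
\end{proof}

Fix a smooth function $\xi$ with $0\leq\xi\leq1$, supported in $P_1$ and equal to $1$ near the origin. For $t<0$ put
\[
\zeta_0=\xi^2\,(-4\pi t)^{-n/2}e^{|x|^2/4t}.
\]
Huisken's identity says that $\p_t\zeta_0+\Delta_T\zeta_0+|\Na^\perp\zeta_0|^2/\zeta_0$ vanishes where $\xi\equiv1$, and elsewhere it is at most $C$. By (F1) we have $2\Na\zeta_0\cdot H-\zeta_0|H|^2\leq|\Na^\perp\zeta_0|^2/\zeta_0$. Hence, for a flow in $P_2$ and a non-exceptional $s\in(-1,0)$, Lemma \ref{lem:weight} gives
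\begin{equation}\label{eq:mv}
\int v\zeta_0\,d\mu_s\leq C\int_{P_1^-}v\,d\m+\int_{\{t\leq s\}}\zeta_0\,g\,d\m.
\end{equation}
Take $v=1$, let $s\to0$ and use (F2). After scaling, we obtain
\begin{equation}\label{eq:lower}
\m(P_r^-(X))\geq C^{-1}r^{n+2}
\end{equation}
whenever $X\in\cM$ and $P_{2r}(X)$ lies in the domain.

\begin{lem}\label{lem:split}
Let $S$ be a Borel set. Suppose that for each compact subset $A$ of the domain there are pairs $(v_k,g_k)$, admissible near $\cM\cap A$, such that $v_k\leq1$, $v_k$ is $C^1$ in $x$, and
\[
\int_A\big(|v_k-1_S|+|\Na^Tv_k|+g_k^+\big)\,d\m\to0.
\]
Then $\mu_t\llcorner S_t$ agrees for almost every $t$ with an integral Brakke flow.
\end{lem}

\begin{proof}
Let $V\in C^1_c$ be a time-dependent vector field. Then
\[
\int v_k\,(\operatorname{div}_TV+H\cdot V)\,d\m=-\int\Na^Tv_k\cdot V\,d\m\to0.
\]
So for almost every $t$, the integral varifold $\mu_t\llcorner S_t$ has mean curvature $H$. In particular $\int_{S_t}(\Delta_T\zeta+\Na\zeta\cdot H)\,d\mu_t=0$. Along a subsequence, $v_k\to1_S$ locally in $L^1(\mu_t)$ for almost every $t$. Passing to the limit in (\ref{eq:weight}), we get (\ref{eq:brakke}) for $\mu_t\llcorner S_t$ and almost all $t_1<t_2$. The essential right limits in $t$ then exist at every time, and they form the required flow.
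\end{proof}

\section{The regularized distance}

Throughout this section, $\cC$ is a weak set flow in $B_4\times I$ and $d$ is given by (\ref{eq:d}). For a function of $t$, we write $D_+$ for its lower right Dini derivative. The result of the section is the following.

\begin{prop}\label{prop:rho}
There are $a=a(n)\in(0,1)$ and a function $\rho$ on $(B_2\times I)\setminus\cC$, smooth in $x$, with $\frac12d\leq\rho\leq2d$ and the following property. For $0<\dd\leq\frac1{16}$, let
\begin{equation}\label{eq:v}
v=\big(1-(\rho/\dd)^a\big)_+^3.
\end{equation}
Then the pair $(v,g)$ with
\begin{equation}\label{eq:g}
g=-\frac{|\Na^Tv|^2}{3(1-v)}
\end{equation}
is admissible on $(B_2\times I)\setminus\cC$.
\end{prop}

\subsection{The evolution of the distance function}

Put $\phi=\frac12d^2$ and $f=\log d$. Fix a time, and consider the region where $0<d<1$. There $\frac12|x|^2-\phi$ is convex, so
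\[
\Na^2\phi=\mathrm{Id}-B
\]
for a nonnegative matrix-valued measure $B=B^{ac}dx+B^{sing}$. By Alexandrov's theorem, $\phi$ has a second order Taylor expansion with Hessian $\mathrm{Id}-B^{ac}$ at almost every $x$.

At such a point, $e=\Na d$ is a unit vector and $d(x-\sigma e)=d(x)-\sigma$ for small $\sigma>0$. Hence $B^{ac}(e,e)=0$, and so $B^{ac}e=0$. Let $e_1,\dots,e_n$ be an orthonormal basis of $e^\perp$ consisting of eigenvectors of $B^{ac}$, with eigenvalues $b_i\geq0$. We also record the identity of measures
\begin{equation}\label{eq:hess}
\Na^2f=d^{-2}\,(\mathrm{Id}-2e\otimes e-B).
\end{equation}

\begin{lem}\label{lem:dini}
At each such point,
\[
D_+\phi\geq\sum_{i=1}^n\Big(\frac1{b_i}-1\Big),
\]
where the right-hand side is $+\infty$ if some $b_i$ vanishes.
\end{lem}

\begin{proof}
Call the point $(x,t)$. Choose numbers $\lambda_i>0$, and let $L$ be the symmetric matrix with $Le=0$ and $Le_i=\lambda_ie_i$. It suffices to show that $D_+\phi\geq q$ whenever
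\begin{equation}\label{eq:q}
q<\sum_i(2\lambda_i-1-\lambda_i^2b_i),
\end{equation}
since the supremum of the right-hand side over all $\lambda_i$ is $\sum(b_i^{-1}-1)$. For $\sigma>0$ define
\[
\Phi(x+z,t+h)=\phi(x,t)+\Na\phi(x,t)\cdot z+\tfrac12\big(\mathrm{Id}-B^{ac}(x)-\sigma\,\mathrm{Id}\big)(z,z)+qh.
\]
If $r$ is small, then $\phi\geq\Phi+\frac\sigma4|z|^2$ for $h=0$ and $|z|\leq r$. By Lemma \ref{lem:ball}, there is $h_0\in(0,r^2)$ such that $\phi\geq\Phi$ for $|z|=r$ and $0\leq h\leq h_0$. We claim that $\phi\geq\Phi$ on the whole cylinder when $\sigma$ and then $r$ are small. This claim proves the lemma.

If the claim fails, then by lower semicontinuity there are an interior point $(x',t')$ with $t'>t$ and a constant $\eta>0$ such that $\Phi'=\Phi-\eta$ satisfies $\Phi'\leq\phi$ for times up to $t'$, with equality at $(x',t')$. For small $r$ we have $0<d(x',t')<1$. Let $y'\in\cC_{t'}$ be a point nearest to $x'$. Since $\Phi'(\cdot,t')\leq\frac12|\cdot-y'|^2$ with equality at $x'$, we have $\Na\Phi(x',t')=x'-y'$. Set
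\[
\ell(y)=x'+L(y-y'),\qquad \psi(y,s)=\tfrac12|y-\ell(y)|^2-\Phi'(\ell(y),s).
\]
For $(y,s)\in\cC$ near $(y',t')$ with $s\leq t'$, we have $\psi\geq(\phi-\Phi')(\ell(y),s)\geq0$. At $(y',t')$,
\[
\psi=0,\quad \Na\psi=y'-x',\quad \p_t\psi=-q,\quad \Na^2\psi=(\mathrm{Id}-L)^2-L\,\Na^2\Phi\,L.
\]
Definition \ref{def:weak} now gives
\[
q\geq\tr_{(x'-y')^\perp}\big(2L-\mathrm{Id}-L(B^{ac}(x)+\sigma\,\mathrm{Id})L\big).
\]
As $r\to0$, the vector $x'-y'=\Na\Phi(x',t')$ tends to $d\,e$. For small $\sigma$ and $r$ this contradicts (\ref{eq:q}).
\end{proof}

Now fix a hyperplane $T$, with unit normal $\nu$ and projection $\Pi$. Write
\[
\nu_i=\nu\cdot e_i,\qquad p_i=|\Pi e_i|^2=1-\nu_i^2,\qquad \gamma=\nu\cdot e,\qquad s=|\Pi e|,
\]
so that $s^2=\sum\nu_i^2=1-\gamma^2$. Define
\begin{equation}\label{eq:Q}
Q=\sum_i\Big(\frac1{b_i}-2p_i+p_ib_i\Big)=\sum_i\frac{\nu_i^2+p_i(1-b_i)^2}{b_i}\ \geq0.
\end{equation}
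By (\ref{eq:hess}) and Lemma \ref{lem:dini},
\begin{equation}\label{eq:log}
D_+f\,dx-\Delta_Tf\geq d^{-2}\big(Q\,dx+\tr_TB^{sing}\big).
\end{equation}
This is Step 1 of the outline. We need three lower bounds for $Q$:
\begin{equation}\label{eq:Qbounds}
|\gamma|\,s^2\leq Q,\qquad s^4\leq Q\,B^{ac}(\nu,\nu),\qquad s+\sum_i\sqrt{p_i}\,|1-b_i|\leq C\,(Q\tr B^{ac})^{1/2}.
\end{equation}
For the first, the $i$-th term of (\ref{eq:Q}) is at least $2\sqrt{p_i}(1-\sqrt{p_i})\geq\sqrt{p_i}\,\nu_i^2$, and $p_i\geq\gamma^2$. The second is the Cauchy-Schwarz inequality $(\sum\nu_i^2)^2\leq\sum\nu_i^2b_i^{-1}\cdot\sum\nu_i^2b_i$. The third follows from the last expression in (\ref{eq:Q}) and $b_i\leq\tr B^{ac}$.

\subsection{Estimates of the averages}

Fix a smooth radial function $\eta\geq0$ supported in $B_1$ with $\int\eta=1$, and a small constant $c>0$ to be chosen. In this subsection we work at a fixed time, near a point $x$. We rescale so that $\frac12\leq d(x)\leq2$, and we assume that the truncation in (\ref{eq:d}) is inactive on $B_c(x)$. Then $\frac14\leq d\leq4$ on $B_c(x)$. For a function or a measure $h$, let $\av h$ be its integral against $c^{-n-1}\eta((\cdot-x)/c)$. Put
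\[
\overline Q=\av{Q\,dx+\tr_TB^{sing}}.
\]

\begin{lem}\label{lem:avg}
If $c$ is small, then
\begin{equation}\label{eq:avg}
\av s\leq Cc^{-1/4}\,\overline Q^{1/2},\qquad \av{|\Pi\Na^2f|}\leq Cc^{-1/2}\,\overline Q^{1/2},
\end{equation}
where $C$ does not depend on $c$.
\end{lem}

\begin{proof}
\emph{Step 1. The second inequality.} Since $\tr B=n+1-\Delta\phi$ and $|\Na\phi|\leq4$, integration by parts gives $\av{\tr B}\leq C/c$. By (\ref{eq:hess}),
\[
d^2\,\Pi\Na^2f=\Big(-\Pi e\otimes e+\sum_i(1-b_i)\,\Pi e_i\otimes e_i\Big)dx-\Pi B^{sing}.
\]
The absolutely continuous part is bounded by the third inequality of (\ref{eq:Qbounds}). For the singular part, every nonnegative symmetric matrix $M$ satisfies $|\Pi M|^2\leq\tr_TM\cdot\tr M$. The Cauchy-Schwarz inequality gives $\av{|\Pi\Na^2f|}\leq C(\overline Q\,\av{\tr B})^{1/2}$, as required.

\emph{Step 2. The first inequality.} Let $A=\{|\gamma|\leq\sqrt c\}\cap B_c(x)$. By the first inequality of (\ref{eq:Qbounds}),
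\[
\av{s\,1_{A^c}}\leq c^{-1/4}\,\overline Q^{1/2}.
\]
On $A$ we have $s^2\geq\frac12$. So the second inequality of (\ref{eq:Qbounds}) gives
\[
\av{s\,1_A}\leq C\,\overline Q^{1/2}\,\av{1_AB^{ac}(\nu,\nu)}^{1/2}.
\]
Consider a line $\sigma\mapsto z+\sigma\nu$ with $z\in x+T$. Along it, the function $k(\sigma)=\sigma-\p_\nu\phi$ is nondecreasing. For almost every such line, $k=\sigma-d\gamma$ and $k'=B^{ac}(\nu,\nu)$ almost everywhere. On $A$ we have $|k|\leq c+4\sqrt c\leq 5\sqrt c$. Since $k$ is monotone, the integral of $k'$ over the part of the line in $A$ is at most $10\sqrt c$. By Fubini's theorem,
\[
\av{1_AB^{ac}(\nu,\nu)}\leq Cc^{-n-1}\cdot c^n\cdot\sqrt c=Cc^{-1/2}.
\]
The lemma is proved.
\end{proof}

The bound for $\av s$ with $c^{-1/2}$ in place of $c^{-1/4}$ is immediate from (\ref{eq:Qbounds}), but it would not suffice below.

\subsection{Construction of the auxiliary function}

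\begin{proof}[Proof of Proposition \ref{prop:rho}]
We divide the proof into four steps.

\emph{Step 1. Definition of $\rho$.} For $x\in B_2$ with $d=d(x,t)>0$, and for $e^\tau\leq d/4c$, set
\[
F(x,t,\tau)=\int f(x+ce^\tau y,t)\,\eta(y)\,dy.
\]
This function is smooth in $(x,\tau)$, and $|F_\tau|\leq2ce^\tau/d\leq\frac12$. For small $c$, the increasing function $\tau-F(x,t,\tau)$ is negative at $e^\tau=d/2$ and positive at $e^\tau=2d$. So there is a unique solution $G=G(x,t)$ of
\begin{equation}\label{eq:G}
G=F(x,t,G).
\end{equation}
We put $\rho=e^G$. Then $\frac12d\leq\rho\leq2d$. By the implicit function theorem, $\rho$ is smooth in $x$. Its spatial derivatives are locally bounded off $\cC$, and $\rho$ and $\Na\rho$ are continuous at the times at which $d$ is continuous.

By Lemma \ref{lem:ball}, $F(x,t+h,\tau)\geq F(x,t,\tau)-Ch/d^2$ for $e^\tau\leq 2d$ and $0\leq h\leq d^2/C$. Since $\tau-F$ has slope at least $\frac12$, it follows for such $h$ that
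\begin{equation}\label{eq:mono}
G(x,t+h)\geq G(x,t)-2Ch/d^2.
\end{equation}

\emph{Step 2. Differentiation of (\ref{eq:G}).} Fix a point with $0<d<\frac14$, and rescale so that $\rho=1$ there. The averages in $F$ are then those of Lemma \ref{lem:avg}. Put $\beta=F_\tau$, so that $|\beta|\leq\frac12$. Differentiating in $x$ gives
\begin{align}
(1-\beta)\Na^TG&=\av{\Na^Tf},\label{eq:G1}\\
(1-\beta)\Delta_TG&=\av{\Delta_Tf}+2\Na^TF_\tau\cdot\Na^TG+F_{\tau\tau}|\Na^TG|^2.\label{eq:G2}
\end{align}
We claim that also
\begin{equation}\label{eq:G3}
(1-\beta)D_+G\geq\av{D_+f}.
\end{equation}
Indeed, let $(1-\beta)q<\av{D_+f}$. The forward difference quotients of $f$ in time are bounded below, by Lemma \ref{lem:ball}. So Fatou's lemma gives
\[
\liminf_{h\downarrow0}\frac{F(x,t+h,G+qh)-F(x,t,G)}h\geq\av{D_+f}+\beta q>q.
\]
Thus $\tau-F(x,t+h,\tau)<0$ at $\tau=G(x,t)+qh$ for small $h$. This means that $G(x,t+h)\geq G(x,t)+qh$, and (\ref{eq:G3}) follows.

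\emph{Step 3. The strict inequality.} If $\overline Q=\infty$, then $D_+G=\infty$ by Lemma \ref{lem:dini} and (\ref{eq:G3}). Assume that $\overline Q<\infty$. By (\ref{eq:G1}) and Lemma \ref{lem:avg},
\begin{equation}\label{eq:e1}
|\Na^TG|\leq C\av s\leq Cc^{-1/4}\,\overline Q^{1/2},\qquad |\Na^TF_\tau|\leq c\,\av{|\Pi\Na^2f|}\leq Cc^{1/2}\,\overline Q^{1/2}.
\end{equation}
Next, let $m(r)=\int f(x+ry,t)\eta(y)\,dy$. This function is even in $r$, and $m''\leq C$ on $[-c,c]$ by (\ref{eq:hess}). Hence $m'(c)\leq Cc$, and
\begin{equation}\label{eq:e2}
F_{\tau\tau}=c\,m'(c)+c^2m''(c)\leq Cc^2.
\end{equation}
Combining (\ref{eq:log}) with (\ref{eq:G2})--(\ref{eq:e2}), we have
\[
(1-\beta)\,(D_+G-\Delta_TG)\geq\Big(\frac1{16}-Cc^{1/4}-Cc^{3/2}\Big)\overline Q.
\]
Now fix $c=c(n)$ so small that the right-hand side is at least $\overline Q/32$. By (\ref{eq:e1}) there is $a=a(n)\in(0,1)$ such that
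\begin{equation}\label{eq:strict}
D_+G-\Delta_TG\geq2a\,|\Na^TG|^2.
\end{equation}
This inequality is scale invariant. It holds for every $T$, at every point with $0<d<\frac14$.

\emph{Step 4. The function $v$.} Put $w=(\rho/\dd)^a$. Where $w<1$ we have $d<2\dd\leq\frac18$, and (\ref{eq:strict}) gives $D_+w-\Delta_Tw\geq|\Na^Tw|^2/w$. The function $(1-w)^3_+$ is convex and nonincreasing in $w$. So the upper right Dini derivative $D^+v$ satisfies
\[
D^+v-\Delta_Tv\leq-3(1-w)^2\,\frac{|\Na^Tw|^2}w\leq-\frac{|\Na^Tv|^2}{3w}\leq-\frac{|\Na^Tv|^2}{3(1-v)},
\]
where we used $w\leq1-v$. Where $w\geq1$, the spatial derivatives of $v$ up to order two vanish, and $D^+v\leq0$ by (\ref{eq:mono}). So $D^+v-\Delta_Tv\leq g$ everywhere off $\cC$.

By (\ref{eq:mono}) again, for fixed $x$ the function $v(x,\cdot)$ is locally the sum of a nonincreasing function and a linear one. Its distributional derivative is therefore at most its pointwise derivative. This proves $L_Tv\leq g$ in the sense of distributions. The continuity required in Definition \ref{def:adm} follows from Step 1.
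\end{proof}

\section{Estimates near the contact set}

In this section we prove Theorem \ref{theo:main}, with $a$ as in Proposition \ref{prop:rho}. After a translation and a rescaling, $X=0$ and $R=1$. We extend the function $v$ of (\ref{eq:v}) by $v=1$ on $\cC$. Since $\frac12d\leq\rho\leq2d$, there is $\Lambda_0=\Lambda_0(n)$ such that
\begin{equation}\label{eq:vprop}
v=0\ \text{ where }d\geq2\dd,\qquad v\geq\tfrac12\ \text{ where }d\leq\dd/\Lambda_0,\qquad 1-v\leq6(d/\dd)^a.
\end{equation}
The next lemma shows that the contact set is removable.

\begin{lem}\label{lem:remove}
Assume (\ref{eq:small}). Then for all $s\in(-1,0)$ outside a countable set,
\begin{equation}\label{eq:remove}
\int v\zeta_0\,d\mu_s\leq C\int_{P_1^-}v\,d\m.
\end{equation}
\end{lem}

\begin{proof}
The set $Z=\cM\cap\cC\cap\overline{P_1^-}$ is compact, and $\m(Z)=0$ by (F3). Given a small $\sigma>0$, cover $Z$ by finitely many cylinders $P_{r_i}(X_i)$ with $X_i=(x_i,t_i)\in Z$, $r_i<\dd$ and $\sum r_i^{n+a}<\sigma$. Define
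\[
\kappa_i=(r_i/\dd)^a,\qquad N_i=\frac{|x-x_i|^2+2n|t-t_i|}{r_i^2},\qquad v_i=1-\kappa_i(N_i-2n-2),
\]
and let $\tilde v=\max\{v,v_1,v_2,\dots\}$. The functions $v_i$ have three properties.

First, $v_i>1\geq v$ on $P_{r_i}(X_i)$. So $\tilde v=\max_jv_j$ on this cylinder.

Second, for every $T$ we have $L_Tv_i=4n\kappa_ir_i^{-2}\,1_{\{t<t_i\}}$.

Third, if $t\leq t_i$ and $v_i\geq v$ at $(x,t)$, then $N_i\leq C$ there. Indeed, $d(X_i)=0$, so Lemma \ref{lem:ball} gives
\[
d(x,t)\leq|x-x_i|+\sqrt{2n(t_i-t)}\leq r_i\sqrt{2N_i}.
\]
By (\ref{eq:vprop}), $\kappa_i(N_i-2n-2)\leq1-v\leq9\kappa_iN_i^{a/2}$, and this bounds $N_i$.

Recall that if finitely many locally bounded functions satisfy $L_Tu_i\leq h_i$ with $h_i\geq0$ bounded, then their maximum $u$ satisfies $L_Tu\leq\sum h_i1_{\{u_i=u\}}$. This follows by mollifying the $u_i$ and approximating the maximum by smooth convex functions which are nondecreasing in each variable. We apply this fact off $\cC$, where $L_Tv\leq0$, and on the cylinders $P_{r_i}(X_i)$, where $v$ plays no role. These open sets cover $\cM\cap\overline{P_1^-}$. Hence $(\tilde v,\tilde g)$ is admissible near that set, where
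\[
\tilde g=\sum_i4n\,\kappa_ir_i^{-2}\,1_{\overline{P_{Cr_i}(X_i)}}.
\]
By (F3), $\int\tilde g\,d\m\leq CA\,\dd^{-a}\sigma$. The function $\zeta_0$ is bounded on $\{t\leq s\}$. So (\ref{eq:mv}) gives
\[
\int v\zeta_0\,d\mu_s\leq\int\tilde v\zeta_0\,d\mu_s\leq C\int_{P_1^-}\tilde v\,d\m+C(s)A\,\dd^{-a}\sigma.
\]
Finally, $\tilde v\leq2n+3$, and $\tilde v=v$ outside the sets $\{v_i>0\}$. The set $\{v_i>0\}$ lies within parabolic distance $C\dd^{a/2}r_i^{1-a/2}$ of $X_i$. As $\sigma\to0$, these sets therefore lie in arbitrarily small neighborhoods of the compact null set $Z$. So $\int_{P_1^-}\tilde v\,d\m\to\int_{P_1^-}v\,d\m$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Assume that $0\in\cM$ and $d(0)\leq1/(32\Lambda_0)$. Choose $\dd$ with $\Lambda_0d(0)<\dd\leq\frac1{16}$. By Lemma \ref{lem:ball},
\[
d\leq d(0)+(1+\sqrt{2n})\,r\quad\text{on }P_r^-.
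\]
So for some $r>0$ we have $v\geq\frac12$ on $P_r^-$, by (\ref{eq:vprop}). As $s\to0$, the mass of $\zeta_0\,\mu_s$ outside $B_r$ tends to zero. By (F2), the lower limit of the left-hand side of (\ref{eq:remove}) is at least $\frac12$. Therefore
\[
\m\big(\{d<2\dd\}\cap P_1^-\big)\geq\int_{P_1^-}v\,d\m\geq\frac1{2C}.
\]
Letting $\dd$ decrease to $\Lambda_0d(0)$, we get (\ref{eq:harnack}) with $\Lambda=2\Lambda_0$ and $\ee=\min\{1/(2C),\,1/(32\Lambda_0)\}$. This proves part (2).

If $X'\in\cM\cap\cC$, we apply part (2) in a small cylinder centered at $X'$. Since $d(X')=0$, it gives $\m(\cM\cap\cC)>0$. This contradicts (\ref{eq:small}) and (F3), and part (1) is proved.
\end{proof}

\section{Proof of the remaining theorems}

\begin{proof}[Proof of Corollary \ref{cor:limit}]
Denote by $\m^j,\mathbf n^j,\m,\mathbf n$ the space-time measures of the four flows, and by $\cM^j,\cN^j,\cM,\cN$ their supports. The measures converge weakly. By (\ref{eq:lower}), the supports converge as closed sets.

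Choose points of $\cM^j$ and of $\cN^j$ tending to $X$. By (F4) and Lemma \ref{lem:ball}, we may move the later of the two points back to the time of the earlier one, at a vanishing cost in distance. This gives $X_j\in\cM^j$ with $X_j\to X$ and $d_j(X_j)\to0$, where $d_j$ is the distance function of $\cN^j$. By Theorem \ref{theo:main}, the sets
\[
\{d_j\leq\Lambda d_j(X_j)\}\cap P_R^-(X_j)
\]
have $\m^j$-measure at least $\ee R^{n+2}$. For large $j$ they lie in any given neighborhood of $E=\cN\cap\overline{P_R^-(X)}$. Hence $\m(E)\geq\ee R^{n+2}$.

For $Y\in E$ and small $r$, (F3) and (\ref{eq:lower}) give $\m(P_{5r}(Y))\leq CA\,\mathbf n(P_r(Y))$. The Vitali covering lemma then shows that $\m\llcorner E\leq CA\,\mathbf n$. So at $\m$-almost every point of $E$, both $\mu_t$ and $\nu_t$ have multiplicity at least one.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:self}]
Write $\cM\setminus Z=M_1\cup M_2$, and let $A\subset W$ be compact. Cover $Z\cap A$ by finitely many cylinders $P_{r_i}(X_i)$ with $\sum r_i^n<\sigma$. Let $\beta_i\geq0$ be smooth functions, supported in $P_{2r_i}(X_i)$ and equal to $1$ on $P_{r_i}(X_i)$, with the usual scale invariant bounds. The function $\theta=(1-\sum\beta_i)_+^3$ vanishes near $Z\cap A$, and
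\[
L_T\theta\leq3\sum|L_T\beta_i|,\qquad|\Na\theta|\leq3\sum|\Na\beta_i|.
\]
By (F3), the integrals of both right-hand sides, and of $1-\theta$, tend to zero with $\sigma$.

The function $1_{M_1}$ extends to a locally constant function near $\cM\setminus Z$. So Lemma \ref{lem:split} applies to the functions $1_{M_1}\theta$, and shows that $\m\llcorner M_1$ is the space-time measure of an integral Brakke flow. Its support is $\overline{M_1}$. The same holds for $M_2$. The two supports meet only in $Z$, and $\cH_P^{n+a}(Z)=0$. By (F4) and part (1) of Theorem \ref{theo:main}, they are disjoint.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:level}]
Write $K=\{u\leq0\}$ as in Section 2, and let $\cC^j=\{u\geq1/j\}$. These are weak set flows disjoint from $\cM$. Their distance functions $d_j$, truncated as in (\ref{eq:d}), decrease pointwise to
\[
d_\infty(x,t)=\min\{1,\dist(x,\RR^{n+1}\setminus K_t)\}.
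\]
Let $S=\cM\cap\{d_\infty=0\}$. Then $\mu_t\llcorner S_t=\mu_t\llcorner\p K_t$.

\emph{Step 1. The restriction to $S$ is a Brakke flow.} The function $\rho$ of Proposition \ref{prop:rho} is defined by the same formula on every ball, so it is defined on the whole complement of $\cC^j$. Let $v_{j,\dd}$ be the corresponding function (\ref{eq:v}). By (\ref{eq:vprop}), $v_{j,\dd}\to1$ on $S$ as $j\to\infty$, and $v_{j,\dd}=0$ where $d_\infty\geq2\dd$. On $\cM$ we therefore have
\[
|v_{j,\dd}-1_S|+(1-v_{j,\dd})\,1_{\{v_{j,\dd}>0\}}\leq2\,(1-v_{j,\dd})\,1_S+1_{\{0<d_\infty<2\dd\}}.
\]
The right-hand side tends to zero in $L^1_{loc}(\m)$ if we let first $j\to\infty$ and then $\dd\to0$. Fix a compact set $A$, and choose a diagonal sequence $v_k$ along which it tends to zero in $L^1(A,\m)$.

Apply Lemma \ref{lem:weight} with the function $g$ of (\ref{eq:g}), and with $\zeta=1$ on $A$. By (F1),
\[
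\int_A\frac{|\Na^Tv_k|^2}{1-v_k}\,d\m\leq C_A,
\]
where $C_A$ does not depend on $k$. Since $\Na v_k=0$ where $v_k=0$, the Cauchy-Schwarz inequality gives
\[
\int_A|\Na^Tv_k|\,d\m\leq\Big(C_A\int_A(1-v_k)\,1_{\{v_k>0\}}\,d\m\Big)^{1/2}\to0.
\]
So Lemma \ref{lem:split} applies to the pairs $(v_k,0)$. This proves the first assertion.

\emph{Step 2. The support.} The set $S$ lies in the closed set $\cM\cap\p K$, and so does the support of $\m\llcorner S$. Conversely, let $X=(x,t)\in\cM\cap\p K$. There are indices $j_k$ and points $(y_k,s_k)\in\cC^{j_k}$ tending to $X$.

If $s_k\geq t$, put $X_k=X$. If $s_k<t$, use (F4) and Lemma \ref{lem:ball} to choose a point $X_k\in\cM$ at time $s_k$ within distance $\sqrt{2n(t-s_k)}$ of $x$. In both cases $X_k\to X$ and $d_{j_k}(X_k)\to0$, where in the first case we apply Lemma \ref{lem:ball} to $\cC^{j_k}$.

Fix a small $R$. Since $d_\infty\leq d_{j_k}$, Theorem \ref{theo:main} at $X_k$ shows that
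\[
\m\big(\{d_\infty\leq\sigma\}\cap P_{2R}(X)\big)\geq\ee R^{n+2}\qquad\text{for every }\sigma>0.
\]
Letting $\sigma\to0$, we get $\m(S\cap P_{2R}(X))\geq\ee R^{n+2}$. So $X$ lies in the support of $\m\llcorner S$, and the theorem is proved.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} L. Ambrosio, H. M. Soner, \emph{Level set approach to mean curvature flow in arbitrary codimension}, J. Differential Geom. 43 (1996), 693--737.

\bibitem{BK} R. H. Bamler, B. Kleiner, \emph{On the multiplicity one conjecture for mean curvature flows of surfaces}, arXiv:2312.02106.

\bibitem{BG} E. Bombieri, E. Giusti, \emph{Harnack's inequality for elliptic differential equations on minimal surfaces}, Invent. Math. 15 (1972), 24--46.

\bibitem{Br} K. A. Brakke, \emph{The motion of a surface by its mean curvature}, Princeton Univ. Press, 1978.

\bibitem{CHHW} K. Choi, R. Haslhofer, O. Hershkovits, B. White, \emph{Ancient asymptotically cylindrical flows and applications}, Invent. Math. 229 (2022), 139--241.

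\bibitem{DF} K. Diederich, J. E. Forn\ae ss, \emph{Pseudoconvex domains: bounded strictly plurisubharmonic exhaustion functions}, Invent. Math. 39 (1977), 129--141.

\bibitem{Ec} K. Ecker, \emph{Regularity theory for mean curvature flow}, Birkh\"auser, 2004.

\bibitem{ES} L. C. Evans, J. Spruck, \emph{Motion of level sets by mean curvature. I}, J. Differential Geom. 33 (1991), 635--681.

\bibitem{HanW} Y. Han, Z. Wang, \emph{Singularities of mean curvature flow with bounded total curvature II: multiplicity one}, arXiv:2611.29956.

\bibitem{HL} F. R. Harvey, H. B. Lawson, \emph{$p$-convexity, $p$-plurisubharmonicity and the Levi problem}, Indiana Univ. Math. J. 62 (2013), 149--169.

\bibitem{HW1} O. Hershkovits, B. White, \emph{Nonfattening of mean curvature flow at singularities of mean convex type}, Comm. Pure Appl. Math. 73 (2020), 558--580.

\bibitem{HW2} O. Hershkovits, B. White, \emph{Avoidance for set-theoretic solutions of mean-curvature-type flows}, Comm. Anal. Geom. 31 (2023), 31--67.

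\bibitem{Il94} T. Ilmanen, \emph{Elliptic regularization and partial regularity for motion by mean curvature}, Mem. Amer. Math. Soc. 108 (1994), no. 520.

\bibitem{Il95} T. Ilmanen, \emph{Singularities of mean curvature flow of surfaces}, preprint (1995), arXiv:2601.21133.

\bibitem{Il96} T. Ilmanen, \emph{A strong maximum principle for singular minimal hypersurfaces}, Calc. Var. PDE 4 (1996), 443--467.

\bibitem{LW} H. Li, B. Wang, \emph{On Ilmanen's multiplicity-one conjecture for mean curvature flow with type-$I$ mean curvature}, arXiv:1811.08654.

\bibitem{Li} G. M. Lieberman, \emph{Regularized distance and its applications}, Pacific J. Math. 117 (1985), 329--352.

\bibitem{Si} L. Simon, \emph{A strict maximum principle for area minimizing hypersurfaces}, J. Differential Geom. 26 (1987), 327--335.

\bibitem{SW} B. Solomon, B. White, \emph{A strong maximum principle for varifolds that are stationary with respect to even parametric elliptic functionals}, Indiana Univ. Math. J. 38 (1989), 683--691.

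\bibitem{Wi} N. Wickramasekera, \emph{A sharp strong maximum principle and a sharp unique continuation theorem for singular minimal hypersurfaces}, Calc. Var. PDE 51 (2014), 799--812.

\bibitem{Alt} \emph{Multiplicity one for mean curvature flow of surfaces at the first singular time}, arXiv:2612.16874.

\end{thebibliography}
\end{document}
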